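\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,stmaryrd}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\foq}{\textsc{foq}}
\newcommand{\pfoq}{\textsc{pfoq}}
\newcommand{\fbqp}{\textsc{fbqp}}
\newcommand{\hd}{\mathbf{head}}
\newcommand{\call}{\mathbf{call}\ }
\newcommand{\asg}{\mathrel{{*}{=}}}
\newcommand{\Jin}{J_{\mathrm{in}}}
\newcommand{\Jout}{J_{\mathrm{out}}}

\begin{document}
\title{A rank criterion for quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We prove that an $n$-qubit unitary whose operator Schmidt rank is at most $D$ across every cut of the qubit list has circuits of size $n^{1+o(1)}\poly(D,\log(1/\eps))$ and error $\eps$. In particular, all matrix product unitaries of polynomial bond dimension have polynomial-size circuits. The size remains polynomial if each cut only admits a sufficiently accurate approximation of polynomial rank, and the results extend to block-encodings of arbitrary operators with optimal normalization up to a factor $2$. We then give a polynomial-time compiler for recursive programs of polynomial rank that denote unitaries. It applies even when their instructions are not unitary or their running time is exponential.
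\end{abstract}

\section{Introduction}

\paragraph{Motivations.}
Implicit complexity looks for criteria that guarantee efficiency without asking the programmer for a bound. Hainry, P\'echoux and Silva~\cite{HPS23} gave such a criterion for a first-order quantum language \foq. Their fragment \pfoq{} captures \fbqp{} and compiles to circuits of polynomial size. It relies on two restrictions: every instruction is unitary, and no branch of a procedure makes two recursive calls.

Both restrictions concern the way a unitary is written down. Natural definitions violate the first by adding up non-unitary terms, and the second by describing a simple operator through an exponentially long computation. One would like a criterion that depends only on the operator denoted, together with a compiler that exploits it.

For states such a criterion is well known. A state of Schmidt rank at most $D$ across every cut of a line of $n$ qubits is prepared by $n\,\poly(D)$ gates~\cite{Schon05}, and approximations at the individual cuts can be merged~\cite{VC06}. Operators are harder. An operator of small rank still factors into local pieces, as a matrix product operator. But the pieces need not be unitary when their product is, and implementing them one by one can succeed with exponentially small probability. We show that the criterion holds for operators nevertheless.

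\paragraph{Contribution.}
We establish the following results.
\begin{itemize}
\item Every unitary of rank $D$ has circuits of size $n^{1+o(1)}\poly(D,\log(1/\eps))$, with no symmetry or conditioning assumption. More generally, every operator $W$ of rank $D$ has a block-encoding of that size with normalization $2\norm W$ (Theorem~\ref{thm:main}(a)).
\item It suffices that each cut has its own rank-$D$ approximation, with error a fixed inverse polynomial in $n$, $D$ and $1/\eps$ (Theorem~\ref{thm:main}(b)). Thus a unitary that can be implemented accurately with little communication across each cut has small circuits (Corollary~\ref{cor:comm}). An accuracy polynomially small in $D$ is necessary (Proposition~\ref{prop:sharp}).
\item For unitaries given as matrix product operators, or as recursive programs with sums, the circuits can be found in polynomial time (Theorem~\ref{thm:compile}).
\item For one-pass programs the only condition left to check is that the program as a whole is unitary, and this is decidable in polynomial time (Proposition~\ref{prop:decide}). Such programs can be added to \pfoq{} without leaving \fbqp{} (Corollary~\ref{cor:fbqp}).
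\end{itemize}
The criterion is sufficient, not necessary. Theorem~\ref{thm:main} asserts the existence of circuits, and we claim an efficient construction only in the setting of Theorem~\ref{thm:compile}. Gates may act on any pair of qubits.

\paragraph{Related work.}
The compiler of~\cite{HPS23} was refined in~\cite{HPS25}, and complexity analysis has been extended to quantum term rewriting~\cite{CHPV26}. Languages with superpositions of terms commonly enforce unitarity by orthogonality conditions on branches~\cite{AG05,SVV18}. We impose no condition on branches.

Matrix product unitaries generated by a single tensor on rings of all lengths are quantum cellular automata~\cite{CPSV17}. For general ones, the closest work we know is by Styliaris, Trivedi and Cirac~\cite{STC25}. They obtain depth $n^{\beta}\poly(D)$, where the bound on $\beta$ grows with $\log D$ and with the logarithm of the inverse of the smallest nonzero Schmidt coefficient. This does not give a polynomial bound in general, even for constant $D$. Our exponent is $1+o(1)$ for all inputs. Nibbi and Mendl~\cite{NM24} block-encode a matrix product operator by dilating each factor, so their normalization is a product of $n$ local norms. Jarkovsk\'y et al.~\cite{JMSC20} merge approximations of a density operator at different cuts along a binary tree, losing a factor polynomial in $D$ at each level. We avoid such a loss by never forming a global approximation of small rank.

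Our proofs borrow several ideas. The factorization uses maximal-volume submatrices~\cite{GT01} and balancing~\cite{Moore81}. Computing a product of matrices by inverting a bidiagonal system is standard in quantum algorithms~\cite{BCOW17,FR21}, and our use of a primal and a dual witness recalls span programs~\cite{Rei09}. The hierarchy of windows in Lemma~\ref{lem:tape} is inspired by Pippenger and Fischer~\cite{PF79}. The compiler uses John's maximal-determinant argument~\cite{John48}.

\section{First-order programs with sums}

\paragraph{Syntax.}
A program declares finitely many procedures, one of which is the main procedure. Each procedure $f$ acts on a list of qubits. It has a value $v_f\in\C$ on the empty list and a body $S^f$ given by
\[
S\ ::=\ \mathbf{skip}\ \mid\ \hd\asg M\ \mid\ \call g\ \mid\ S;S\ \mid\ S+S .
\]
Here $M$ is an arbitrary $2\times2$ matrix, applied to the first qubit, and $\call g$ runs $g$ on the remaining qubits. As in~\cite{HPS23}, all constants are approximable in polynomial time. A quantum case on the first qubit is the statement
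$(\hd\asg\ket0\bra0;S_0)+(\hd\asg\ket1\bra1;S_1)$.

The number of calls of a statement is defined by adding over ``$;$'' and taking the maximum over ``$+$''. A program is \emph{one-pass} if this number is at most $1$ for every body.

\paragraph{Semantics.}
On $n$ qubits, $f$ denotes an operator $\sem f_n$. We set $\sem f_0=v_f$ and, for $n\ge1$, $\sem f_n=\sem{S^f}_n$, where
\begin{gather*}
\sem{\mathbf{skip}}_n=I,\qquad \sem{\hd\asg M}_n=M\otimes I,\qquad \sem{\call g}_n=I\otimes\sem g_{n-1},\\
\sem{S;S'}_n=\sem{S'}_n\sem S_n,\qquad \sem{S+S'}_n=\sem S_n+\sem{S'}_n .
\end{gather*}
A program is \emph{unitary} if its main procedure denotes a unitary for every $n$. It has \emph{bounded growth} if there is a constant $c$ with $\norm{\sem f_n}\le c^{n+1}$ for all $f$ and $n$. One-pass programs have bounded growth, and so do programs whose procedures are all unitary. We write $\norm\cdot$ for the operator norm and $\norm\cdot_F$ for the unnormalized Frobenius norm.

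\begin{example}\label{ex:inc}
Let $v_{\mathrm{inc}}=v_{\mathrm{wrap}}=1$ and
\begin{align*}
S^{\mathrm{inc}}&=\call\mathrm{inc}+(\hd\asg(\mathrm{NOT}-I);\call\mathrm{wrap}),\\
S^{\mathrm{wrap}}&=\hd\asg\ket0\bra1;\call\mathrm{wrap}.
\end{align*}
Then $\sem{\mathrm{inc}}_n$ adds $1$ modulo $2^n$, with the most significant bit first. This one-pass program is unitary, although its instructions are not.
\end{example}

\paragraph{Rank and chains.}
Let $W$ act on the space $\Hs$ of $n$ qubits. Its rank $\rk_k(W)$ at the cut $k$ is the least $r$ such that $W=\sum_{a=1}^r X_a\otimes Y_a$, with $X_a$ acting on the first $k$ qubits and $Y_a$ on the others. We put
\[
\rk(W)=\max_k\rk_k(W),\qquad
\rk^\eta(W)=\max_k\ \min\{\rk_k(W'):\norm{W-W'}\le\eta\}.
\]
In the second definition, $W'$ may depend on $k$.

A \emph{chain} of width $D$ is a sequence $M_1,\dots,M_n$, where $M_k$ acts on a \emph{bond register} $\C^D$ and on qubit $k$. We also view $M_k$ as a $D\times D$ matrix whose entries are operators on qubit $k$. Identities on other qubits are left implicit. We write $M_{(i,j]}=M_{i+1}\cdots M_j$. The chain \emph{computes} the operator $\bra1M_{(0,n]}\ket1$ on $\Hs$, which has rank at most $D$. Chains are matrix product operators with open boundary.

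In a one-pass program with $r$ procedures, add a procedure denoting the identity. Induction on statements then gives $2\times2$ matrices $M_{fg}$, computable in polynomial time, with
\begin{equation}\label{eq:onepass}
\sem f_n=\sum_g M_{fg}\otimes\sem g_{n-1}.
\end{equation}
So every $\sem f_n$ has rank at most $r+1$. Other programs may have small rank too. The body $\call f;\call f;\hd\asg G$ makes exponentially many calls, but with $v_f=1$ it denotes $G\otimes G^2\otimes G^4\otimes\cdots$, of rank $1$.

\begin{proposition}\label{prop:decide}
For one-pass programs with constants in a fixed number field closed under conjugation, unitarity is decidable in polynomial time.
\end{proposition}
\begin{proof}
By~\eqref{eq:onepass}, the function $(x,y)\mapsto\bra x\sem f_n^\dagger\sem f_n\ket y$ is computed, for all $n$, by one weighted automaton with $(r+1)^2$ states over the alphabet $\{0,1\}^2$. The function $(x,y)\mapsto\langle x|y\rangle$ needs one state. Equivalence of weighted automata is decidable in polynomial time by linear algebra~\cite{Sch61,Tzeng92}.\qed
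\end{proof}

\paragraph{Circuits.}
Circuits consist of one- and two-qubit gates, with ancillas initialized to $\ket0$. Passing to a fixed universal gate set costs a polylogarithmic factor~\cite{NC}, which all our final bounds absorb. The \emph{block} of a circuit $C$ is the operator $\bra0C\ket0$ obtained by projecting the ancillas on $\ket0$. The circuit \emph{implements} $U$ within $\eps$ if $\norm{C(\psi\otimes\ket0)-U\psi\otimes\ket0}\le\eps$ for all unit vectors $\psi$. We use two standard tools.

\begin{description}
\item[Amplification~\cite{BCCKS15}.] If the block $X$ of $C$ is within $\eps$ of $U/2$, with $U$ unitary, then three uses of $C^{\pm1}$ and two reflections on the ancillas implement $U$ within $O(\eps)$. Indeed, the new block is $3X-4XX^\dagger X$. It is $O(\eps)$-close to $U$ and has singular values $1-O(\eps^2)$. For $\eps=0$ the implementation is exact.
\item[Singular value transformation~\cite{GSLW19}.] Let $C$ have block $\sum_i\sigma_i\ket{u_i}\bra{v_i}$, and let $p$ be a real odd polynomial of degree $d$ with $|p|\le1$ on $[-1,1]$. Then $d$ uses of $C^{\pm1}$, interleaved with phase operations on the ancillas and on one extra qubit, give the block $\sum_ip(\sigma_i)\ket{u_i}\bra{v_i}$. There are such polynomials that are
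\begin{enumerate}
\item[(P1)] within $\xi$ of $\kappa/(2x)$ on $[\kappa,1]$, with $d=O(\kappa^{-1}\log(1/(\kappa\xi)))$;
\item[(P2)] within $\xi$ of $\gamma x$ on $[0,3/(4\gamma)]$, with $d=O(\gamma\log(\gamma/\xi))$, for $\gamma>1$.
\end{enumerate}
The phases can be computed in polynomial time~\cite{Haah19}.
\end{description}

\section{Soundness of the rank criterion}

In this section we prove the main result.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. Let $W$ be an operator on $n$ qubits with $\norm W\le1$, and let $0<\eps<1/2$.
\begin{enumerate}
\item[(a)] If $\rk(W)\le D$, then there is a circuit of size $n^{1+o(1)}\poly(D,\log(1/\eps))$ whose block is within $\eps$ of $W/2$.
\item[(b)] If $\rk^\eta(W)\le D$ for $\eta=c\,\eps^4n^{-2}D^{-16}$, then there is such a circuit of size $n^{1+o(1)}\poly(D,1/\eps)$.
\end{enumerate}
If $W$ is unitary, then circuits of the same sizes implement $W$ within $\eps$.
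\end{theorem}

We first factor $W$ so that the norms of the factors do not accumulate. We then recover $W$ from the factors by solving a linear system, with a machine whose head walks along the qubits.

\paragraph{Stable factorizations.}
The two parts of the theorem use two notions of stability.

\begin{definition}
Let $K\ge1$. A chain is \emph{$K$-stable} if $\norm{M_{(i,j]}}\le K$ for all $i<j$.

A \emph{$(K,e)$-witness} that a chain represents $W$ consists of operators $A_k:\C^D\otimes\Hs\to\Hs$ and $B_k:\Hs\to\C^D\otimes\Hs$, for $0\le k\le n$, such that all $M_k$, $A_k$, $B_k$ have norm at most $K$ and
\begin{gather*}
A_0=\bra1,\qquad B_n=\ket1,\qquad A_0B_0=W,\\
\norm{A_{k-1}M_k-A_k}\le e,\qquad \norm{M_kB_k-B_{k-1}}\le e\qquad(1\le k\le n).
\end{gather*}
\end{definition}

A chain with a witness need not compute an operator close to $W$, since the errors may be amplified exponentially along the product.

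\begin{lemma}\label{lem:factor}
Let $\norm W\le1$.
\begin{enumerate}
\item[(a)] If $\rk(W)\le D$, then $W$ is computed by a $D^2$-stable chain of width $D$.
\item[(b)] If $\rk^\eta(W)\le D$ with $0<\eta\le1/(5D^2)$, then some chain of width $D$ has a $(D^2,7D^4\sqrt\eta)$-witness that it represents $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{left functional} at the cut $k$ is a linear functional on the operators on the first $k$ qubits, normed dually to the operator norm. Right functionals are defined likewise on the other qubits. We write $\varphi\cdot Z$ and $Z\cdot\psi$ for the results of applying them to the corresponding tensor factor of $Z$. A functional of norm at most $1$ is a convex combination of maps $X\mapsto\bra uX\ket v$ with $\norm u,\norm v\le1$. Hence
\begin{equation}\label{eq:slice}
\norm{\varphi\cdot Z}\le\norm\varphi\norm Z,\qquad\norm{Z\cdot\psi}\le\norm Z\norm\psi .
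\end{equation}
If $\rk_k(Z)\le\rho$, then
\begin{equation}\label{eq:auerbach}
\norm Z\le\rho\max_{\norm\varphi,\norm\psi\le1}|\varphi\cdot Z\cdot\psi| .
\end{equation}
To see this, take an Auerbach basis $(X_a)$ of the span of the left factors of $Z$, so that the $X_a$ and their dual functionals $\varphi_a$ have norm $1$. Extend the $\varphi_a$ by the Hahn--Banach theorem. Then $Z=\sum_aX_a\otimes(\varphi_a\cdot Z)$, and \eqref{eq:auerbach} follows.

\smallskip\noindent\emph{Step 1: one cut.}
Fix $0<k<n$ and a threshold $\delta>0$. Among all $0\le r\le D+1$ and all left and right functionals $\varphi_1,\dots,\varphi_r$ and $\psi_1,\dots,\psi_r$ of norm at most $1$, choose those that maximize
\[
\delta^{-r}|\det G|,\qquad G_{ab}=\varphi_a\cdot W\cdot\psi_b .
\]
The empty choice has value $1$, so $G$ is invertible. Let $\mathbf a$ be the row of operators $W\cdot\psi_b$, let $\mathbf b$ be the column of operators $\varphi_a\cdot W$, and put $R=W-\mathbf aG^{-1}\mathbf b$. Maximality has three consequences.
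\begin{enumerate}
\item[(i)] Replacing one functional cannot increase $|\det G|$. By Cramer's rule, every entry of $\mathbf aG^{-1}$ and of $G^{-1}\mathbf b$ has norm at most $1$.
\item[(ii)] Deleting a row and a column cannot increase the value. So the entries of $G^{-1}$ have modulus at most $1/\delta$. The entries of $G$ have modulus at most $1$, so its singular values lie in $[\delta/r,r]$.
\item[(iii)] Adding functionals $\varphi,\psi$ multiplies $\det G$ by the Schur complement $\varphi\cdot R\cdot\psi$. If $r\le D$, it follows that $|\varphi\cdot R\cdot\psi|\le\delta$ whenever $\norm\varphi,\norm\psi\le1$.
\end{enumerate}

In case (a), take $\delta$ so small that the maximum is attained with $r=\rk_k(W)$. All larger determinants vanish, so $R=0$.

In case (b), take $\delta=5D^2\eta\le1$, and let $W'$ satisfy $\rk_k(W')\le D$ and $\norm{W-W'}\le\eta$. If $r=D+1$, then $G$ is entrywise $\eta$-close to a singular matrix. Its least singular value is then at most $r\eta<\delta/r$, contradicting (ii). So $r\le D$. The operator $R-(W-W')$ has rank at most $2D$ at this cut. By (iii) and \eqref{eq:auerbach},
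\begin{equation}\label{eq:R}
\norm R\le\eta+2D(\delta+\eta)\le3D\delta .
\end{equation}

\smallskip\noindent\emph{Step 2: balancing.}
Let $G=X\Sigma Y^\dagger$ be a singular value decomposition, with singular values $\sigma_a$. Define a column and a row of functionals by
\[
\Phi=\Sigma^{-1/2}X^\dagger(\varphi_a)_a,\qquad\Psi=(\psi_b)_b\,Y\Sigma^{-1/2}.
\]
Then $W\cdot\Psi=(\mathbf aG^{-1})X\Sigma^{1/2}$ and $\Phi\cdot W=\Sigma^{1/2}Y^\dagger(G^{-1}\mathbf b)$. Rows and columns of $X$ and $Y$ have $\ell_1$-norm at most $\sqrt D$. Together with (i), this gives
\begin{gather}
\norm{\Phi_a},\ \norm{\Psi_a}\le\sqrt{D/\sigma_a},\qquad
\norm{\Phi_a\cdot W},\ \norm{W\cdot\Psi_a}\le\sqrt{D\sigma_a},\label{eq:balanced}\\
\sum_a(W\cdot\Psi_a)\otimes(\Phi_a\cdot W)=W-R.\label{eq:skeleton}
\end{gather}

\smallskip\noindent\emph{Step 3: all cuts.}
Mark the objects of the cut $k$ with a superscript $k$. Let $\Phi^0$ and $\Psi^n$ each consist of the identity functional on $\C$. For $0\le i<j\le n$, let $T^{ij}$ be the matrix with entries
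\[
T^{ij}_{ab}=\Phi^i_a\cdot W\cdot\Psi^j_b ,
\]
padded with zeros to size $D\times D$. These entries are operators on the qubits $i+1,\dots,j$. If $0<i<j<n$, we can apply the two functionals in either order, and \eqref{eq:slice} and \eqref{eq:balanced} give
\[
\norm{T^{ij}_{ab}}\le D\min\Bigl\{\sqrt{\sigma^j_b/\sigma^i_a},\ \sqrt{\sigma^i_a/\sigma^j_b}\Bigr\}\le D .
\]
If $i=0$ or $j=n$, the same bound follows from \eqref{eq:balanced}, $\sigma_a\le D$ and $\norm W\le1$. Hence $\norm{T^{ij}}\le D^2$. By \eqref{eq:skeleton}, for $i<j<l$,
\begin{equation}\label{eq:compose}
T^{ij}T^{jl}=T^{il}-\Phi^i\cdot R^j\cdot\Psi^l .
\end{equation}

Set $M_k=T^{k-1,k}$. In case (a) all $R^j$ vanish, so $M_{(i,j]}=T^{ij}$. The chain is $D^2$-stable and computes $T^{0n}_{11}=W$.

In case (b), set $A_k=\bra1T^{0k}$ for $k>0$ and $B_k=T^{kn}\ket1$ for $k<n$, with $A_0=\bra1$ and $B_n=\ket1$. Then $A_0B_0=W$. By (ii) and \eqref{eq:balanced}, every functional $\Phi^k_a$ or $\Psi^k_b$ has norm at most $D/\sqrt\delta$. By \eqref{eq:compose} and \eqref{eq:R}, each entry of $A_{k-1}M_k-A_k$ and of $M_kB_k-B_{k-1}$ has norm at most $3D\delta\cdot D/\sqrt\delta$. Each of these operators therefore has norm at most $3D^3\sqrt\delta\le7D^4\sqrt\eta$.\qed
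\end{proof}

\paragraph{Walking along the qubits.}
A \emph{tape machine} has a control register, a cyclic tape of $m$ cells of $w$ qubits each, and a head position in $\mathbb Z_m$, which may be in superposition. Here $m\ge4$ is a power of two. A \emph{step} either applies a circuit of size at most $g$ to the control register and the scanned cell, or moves the head by $\pm1$ under the control of a qubit of the control register. A direct simulation touches every cell at every step, as in Yao's construction~\cite{Yao93,MW19}. That would prove Theorem~\ref{thm:main} with $n^{2+o(1)}$ in place of $n^{1+o(1)}$. The next lemma saves the extra factor.

\begin{lemma}\label{lem:tape}
Every sequence of $t$ steps is implemented exactly by a circuit of size $(t+m)(g+w)\,2^{O(\sqrt{\log m})}$.
\end{lemma}

\begin{proof}
Fix $\beta=2^{\lceil\sqrt{\log m}\rceil}$. For a power of two $\ell$ with $4\le\ell\le m$, let $\ell\,s(\ell)$ be the worst-case size needed for at most $\ell/4$ steps on a tape of $\ell$ cells. If $\ell\le4\beta$, direct simulation gives $s(\ell)=O(g+\beta w\log m)$.

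Otherwise put $\ell'=\ell/\beta$, and split the steps into $\beta$ segments of at most $\ell'/4$ steps. Let $V$ be the unitary of one segment, and let $p$ be the head register. Consider the following circuit.
\begin{enumerate}
\item Prepare an ancilla $d$ in uniform superposition over $[0,\ell')$, and subtract $d$ from $p$.
\item Rotate the tape so that the cell with index $p$ comes first.
\item Run the segment recursively on the first $\ell'$ cells, viewed as a cyclic tape with head register $d$.
\item Undo the rotation, and add $d$ to $p$.
\item Apply to $d$ the inverse of a preparation of the uniform superposition over $[\ell'/4,\ell'/2)$.
\end{enumerate}
Expand $V$ as a sum over sequences of head displacements. Fix such a sequence and a final value of $d$ in $[\ell'/4,\ell'/2)$. They determine the initial value of $d$. The trajectory stays within distance $\ell'/4$ of its end, so it does not wrap around the short tape. It therefore acts on the control register, the tape and $p$ exactly as the corresponding term of $V$ does. Summing over the $\ell'/4$ final values gives each term the coefficient
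\[
(\ell'/4)\cdot\ell'^{-1/2}\cdot(\ell'/4)^{-1/2}=1/2 .
\]
So the block is $V/2$, and amplification implements $V$ exactly.

A controlled rotation of the tape costs $O(\ell w\log\ell)$ gates. Hence $s(\ell)\le3s(\ell/\beta)+O(\beta w\log m)$. The recursion has depth $O(\sqrt{\log m})$, so $s(m)\le(g+w)2^{O(\sqrt{\log m})}$. Finally, cut the $t$ steps into $\lceil4t/m\rceil$ groups.\qed
\end{proof}

\paragraph{From chains to circuits.}
We now turn either kind of stability into a circuit.

\begin{lemma}\label{lem:circuit}
Let $\norm W\le5/4$ and $0<\eps\le1/80$, and consider a chain of width $D$. There is a circuit whose block is within $O(\eps)$ of $W/2$ in each of the following cases.
\begin{enumerate}
\item[(a)] The chain is $K$-stable and computes $W$. The size is $n^{1+o(1)}\poly(D,K,\log(1/\eps))$, and the circuit can be computed in time $\poly(n,D,K,\log(1/\eps))$ from approximations of the $M_k$.
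\item[(b)] The chain has a $(K,e)$-witness that it represents $W$, with $e\le\eps^2/(2nK^2)$. The size is $n^{1+o(1)}\poly(D,K,1/\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the power of two with $n\le h<2n$. Use a tape with cells $0,\dots,4h-1$. Put qubit $k$ in cell $h+k$ and dummy qubits in the other cells. Let $N_{h+k}=M_k$ for $1\le k\le n$, let $N_0=0$, and let $N_p=I$ otherwise. On the head, the bond register and $\Hs$, define
\begin{gather*}
L=I-\sum_{p\ge1}\ket{p-1}\bra p\otimes N_p,\\
\Jin=h^{-1/2}\sum_{p\ge3h}\ket p\otimes\ket1,\qquad
\Jout=h^{-1/2}\sum_{p<h}\bra p\otimes\bra1 .
\end{gather*}

\smallskip\noindent\emph{Step 1: a regularized inverse.}
Put $\lambda=K+1$. Choose a unitary dilation of each $N_p/K$ on $O(\log D)$ qubits. All these dilations can be written with one circuit template containing $O(D^2)$ angles~\cite{NC}. Store the angles for $N_p$ in cell $p$. The machine can then apply the dilation at the scanned cell and move left. Taking a linear combination with the identity gives a constant number of steps whose block is $L/\lambda$. We analyze this operation with exact angles. It will be used $\poly(n,K,1/\eps)$ times, so $b=O(\log(nDK/\eps))$ bits per angle suffice, and $g,w=\poly(D,b)$.

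Set $\tau=1/(4hK)$ in case (a) and $\tau=\eps/(hK^2)$ in case (b). Apply (P1) to $L^\dagger/\lambda$, with $\kappa=\tau/\lambda$ and $\xi=\eps\tau^2/\lambda^2$. Write the resulting block as $(\tau/2)F$. If $L=\sum_i\sigma_i\ket{u_i}\bra{v_i}$, then $F=\sum_i\phi(\sigma_i)\ket{v_i}\bra{u_i}$, where
\[
|\phi(\sigma)|\le2/\tau\ \text{ for all }\sigma\le\lambda,\qquad
|\phi(\sigma)-1/\sigma|\le2\xi/\tau\ \text{ for }\tau\le\sigma\le\lambda .
\]
Considering $\sigma<\tau$ and $\sigma\ge\tau$ separately, we obtain
\begin{equation}\label{eq:F}
\norm F\le2/\tau,\qquad\norm{LFL-L}\le3\tau .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\norm{h^{-1}\Jout F\Jin-W}\le20\eps .
\end{equation}

\smallskip\noindent\emph{Step 2: the claim in case (a).}
We have $L^{-1}=\sum_{p\le q}\ket p\bra q\otimes N_{p+1}\cdots N_q$. Each of its $4h$ block diagonals has norm at most $K$, so all singular values of $L$ are at least $\tau$. Hence $\norm{F-L^{-1}}\le2\xi/\tau\le\eps$. Since $\Jout L^{-1}\Jin=hW$, the claim follows.

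\smallskip\noindent\emph{Step 3: the claim in case (b).}
Here $L$ may be badly conditioned, and we use the witness instead. Let $k(p)$ be the element of $\{0,\dots,n\}$ closest to $p-h$. Define
\begin{align*}
x&=h^{-1/2}\sum_p\min(h,4h-p)\,\ket p\otimes B_{k(p)},\\
y&=h^{-1/2}\sum_p\min(h,p+1)\,\bra p\otimes A_{k(p)} .
\end{align*}
Then $\norm x,\norm y\le2hK$ and $\Jout x=hA_0B_0=hW$. Moreover,
\[
Lx=\Jin+E_1,\qquad yL=\Jout+E_2 ,
\]
where the only possibly nonzero components of $E_1$ and $E_2$ are $\sqrt h\,(B_{k-1}-M_kB_k)$ and $\sqrt h\,(A_k-A_{k-1}M_k)$ respectively, for $1\le k\le n$. Thus $\norm{E_1},\norm{E_2}\le he\le1$. Expanding $yLFLx$ and $yLx$ gives
\[
\Jout F\Jin-hW=y(LFL-L)x+E_2x-\Jout FE_1-E_2F(\Jin+E_1).
\]
By \eqref{eq:F}, the norm of this operator divided by $h$ is at most
\[
12hK^2\tau+2hKe+6e/\tau\le12\eps+2\eps+6\eps .
\]
This proves \eqref{eq:claim}.

\smallskip\noindent\emph{Step 4: normalization and size.}
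Let $\gamma=1/(\tau h)$, which equals $4K$ in case (a) and $K^2/\eps$ in case (b). Step 1 uses $t=O(h\gamma K\log(1/(\kappa\xi)))$ steps of the machine, since the interleaved phase operations act only on the control register. Lemma~\ref{lem:tape} turns them into a circuit. Add the loading and unloading of the angles, the preparation of $\Jin$, and the inverse preparation of $\Jout^\dagger$. The block becomes $W'/(2\gamma)$, where $\norm{W'-W}\le20\eps$ and so $\norm{W'}\le3/2$. Applying (P2) with error $\eps$ gives a block within $\eps$ of $W'/2$, using $O(\gamma\log(\gamma/\eps))$ copies of the circuit and its inverse.

The total size is $n\,2^{O(\sqrt{\log n})}\poly(D,K,\gamma,b)$, as required. Every part of the construction is computable from the $M_k$ in time polynomial in this size.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Combine Lemmas~\ref{lem:factor} and~\ref{lem:circuit} with $K=D^2$, after dividing $\eps$ by a suitable constant. In case (b), the requirement $7D^4\sqrt\eta\le\eps^2/(2nD^4)$ holds as soon as $\eta\le\eps^4/(196\,n^2D^{16})$. If $W$ is unitary, apply amplification.\qed
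\end{proof}

\paragraph{Communication and sharpness.}
Split the qubits at a cut between two parties. They share no entanglement, may apply arbitrary local unitaries, and may use ancillas, which they must restore as in the definition of implementation.

\begin{corollary}\label{cor:comm}
Suppose that, for every cut, the parties can implement $U$ within $c\,\eps^4n^{-2}2^{-16q}$ by exchanging $q$ qubits. Then a circuit of size $n^{1+o(1)}\poly(2^q,1/\eps)$ implements $U$ within $\eps$.
\end{corollary}
\begin{proof}
Sending a qubit is a sum of two product operators. Local operations and the projection of local ancillas do not increase the rank. So the block of each protocol has rank at most $2^q$ at its cut, and Theorem~\ref{thm:main}(b) applies.\qed
\end{proof}

We have not optimized the exponent $16$ in Theorem~\ref{thm:main}(b). The next result shows that it cannot be replaced by any number below $1/2$.

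\begin{proposition}\label{prop:sharp}
For even $n$, there is a diagonal unitary $U$ with $\rk^\eta(U)=O(n/\eta^2)$ for all $0<\eta<1$, such that implementing $U$ within $1/2$ requires $2^{\Omega(n)}$ gates.
\end{proposition}
\begin{proof}
For a permutation $\pi$ of $\{0,1\}^{n/2}$, let $U_\pi$ negate the basis states $\ket{u\,\pi(u)}$ and fix the others. At a cut $k\ge n/2$, a prefix $x$ has at most one suffix $z(x)$ such that $x\,z(x)$ is negated. By Hoeffding's inequality, there are real unit vectors $v_z$ of dimension $O(n/\eta^2)$, one for each suffix, whose pairwise inner products have modulus at most $\eta/2$. Consider the diagonal operator with entry $1-2\langle v_{z(x)},v_z\rangle$ at $xz$, and with entry $1$ when $z(x)$ does not exist. It is $\eta$-close to $U_\pi$ and has rank $O(n/\eta^2)$ at this cut. For $k<n/2$, exchange prefixes and suffixes.

There are $(2^{n/2})!$ operators $U_\pi$, at pairwise distance $2$. Circuits of size $s\ge n$ have a $1/4$-net of cardinality $s^{O(s)}$. So some $U_\pi$ requires $s=2^{\Omega(n)}$.\qed
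\end{proof}

\section{Compilation to almost linear-size quantum circuits}

Lemma~\ref{lem:factor} optimizes over functionals on exponentially large spaces, so it does not give an algorithm. For unitaries, we can replace this optimization by a small convex program.

\begin{lemma}\label{lem:gauge}
Given a chain of width $D$ with entries in $\mathbb Q(i)$ that computes an operator $W$ with $\norm{W^\dagger W-I}_F\le1/4$, one can compute in polynomial time, to any requested number of bits, a $3D$-stable chain of width $D$ that computes $W$.
\end{lemma}

\begin{proof}
First minimize the chain, by the usual linear algebra for weighted automata~\cite{Sch61}. We may then view $M_k$ as an $r_{k-1}\times r_k$ matrix, with $r_0=r_n=1$ and $r_k\le D$. The entries of the row $A_k=M_{(0,k]}$ are linearly independent, and so are the entries of the column $B_k=M_{(k,n]}$. Regard $B_k^\dagger QB_k$ as an operator on the last $n-k$ qubits, and define the convex set
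\[
\mathcal S_k=\{Q\in\C^{r_k\times r_k}:Q\succeq0,\ \norm{B_k^\dagger QB_k-I}_F\le1/2\}.
\]
Let $i<j$, let $\omega$ be a unit vector on the qubits $i+1,\dots,j$, and let $Q\in\mathcal S_i$. Put $Q^\omega=\bra\omega M_{(i,j]}^\dagger QM_{(i,j]}\ket\omega$. Then
\[
B_j^\dagger Q^\omega B_j-I=\bra\omega(B_i^\dagger QB_i-I)\ket\omega .
\]
Compression by an isometry does not increase the Frobenius norm, so
\begin{equation}\label{eq:pull}
Q^\omega\in\mathcal S_j .
\end{equation}

\smallskip\noindent\emph{Choosing the forms.}
Set $Q_0=Q_n=1$. For $0<k<n$, choose $Q_k\in\mathcal S_k$ whose determinant is at least $\mathrm e^{-1}$ times the maximum over $\mathcal S_k$. This takes polynomial time by the ellipsoid method~\cite{GLS88}, for the following reasons.
\begin{itemize}
\item The function $\log\det$ is concave. The squared constraint is a quadratic polynomial in $Q$, whose coefficients are traces of products of at most four entries of $B_k$ and their adjoints. Transfer matrices of dimension at most $D^4$ compute these traces exactly.
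\item The Gram matrices of the entries of $A_k$ and of $B_k$ are positive definite and have polynomial bit size. Their eigenvalues therefore lie between $2^{-\poly}$ and $2^{\poly}$.
\item Taking the trace in the constraint and using the Gram matrix of $B_k$ shows that $\mathcal S_k$ lies in a ball of radius $2^{\poly}$.
\item The average of $Q_0^\omega$ over a basis of the first $k$ qubits is the normalized Gram matrix of $A_k$. It satisfies the constraint with $1/4$ in place of $1/2$. So $\mathcal S_k$ contains a known ball of Hermitian matrices of radius $2^{-\poly}$.
\end{itemize}

We claim that $Q\preceq8D\,Q_k$ for all $Q\in\mathcal S_k$ and $k\ge1$. For $k=n$ this holds because $\mathcal S_n=[1/2,3/2]$. Otherwise, write $r=r_k$, and let $\mu$ be the largest eigenvalue of $Q_k^{-1/2}QQ_k^{-1/2}$. The matrix $(1-1/r)Q_k+Q/r$ lies in $\mathcal S_k$. Its determinant is at least
\[
(1-1/r)^{r-1}\,\frac\mu r\,\det Q_k\ \ge\ \frac\mu{\mathrm e\,r}\,\det Q_k .
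\]
Hence $\mu\le\mathrm e^2r\le8D$.

\smallskip\noindent\emph{The new chain.}
Put $M'_k=Q_{k-1}^{1/2}M_kQ_k^{-1/2}$. This chain also computes $W$. For $i<j$, let $P=M'_{(i,j]}=Q_i^{1/2}M_{(i,j]}Q_j^{-1/2}$. By \eqref{eq:pull} and the claim, every unit vector $\omega$ satisfies
\[
\bra\omega P^\dagger P\ket\omega=Q_j^{-1/2}Q_i^\omega Q_j^{-1/2}\preceq8D\,I .
\]
So each of the at most $D$ block columns of $P$ has norm at most $\sqrt{8D}$, and $\norm P\le\sqrt8\,D\le3D$. The eigenvalues of the $Q_k$ lie between $2^{-\poly}$ and $2^{\poly}$, so the $M'_k$ can be approximated in polynomial time.\qed
\end{proof}

\begin{theorem}\label{thm:compile}
Let $0<\eps<1/2$. In each of the following settings, a circuit of size $n^{1+o(1)}\poly(D,\log(1/\eps))$ that implements the $n$-qubit unitary $U$ within $\eps$ can be computed in time polynomial in $n$, $D$, $\log(1/\eps)$ and the length of the input.
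\begin{enumerate}
\item[(a)] The input is a chain of width $D$ over $\mathbb Q(i)$ that computes an operator within Frobenius distance $c'\eps$ of $U$, where $c'>0$ is an absolute constant.
\item[(b)] A unitary program of bounded growth is fixed, and $U$ is its denotation on $n$ qubits. The input is $n$ and a bound $D$ on the ranks of all $\sem f_m$ with $m\le n$.
\end{enumerate}
In particular, every unitary one-pass program compiles to circuits of size $n^{1+o(1)}\poly(\log(1/\eps))$.
\end{theorem}

\begin{proof}
(a) For $c'$ small enough, the operator computed by the chain satisfies the hypothesis of Lemma~\ref{lem:gauge} and has norm at most $5/4$. Apply that lemma, then Lemma~\ref{lem:circuit}(a) with error a small multiple of $\eps$, then amplification.

(b) We use tensor-train rounding~\cite{Ose11}. Given a chain for an operator $Z$ on $m$ qubits, and integers $D$ and $b$, it returns in polynomial time a chain of width $D$ whose Frobenius distance to $Z$ is at most $\sqrt m\,\Delta+2^{-b}$. Here $\Delta$ is the Frobenius distance from $Z$ to the operators of rank at most $D$. The output is in orthonormal form, so its entries can be stored with $O(b+\log(mD)+\log(2+\norm Z_F))$ bits.

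We compute, for $m=0,\dots,n$ and for all procedures $f$, a chain of width $D$ within Frobenius distance $\delta_m\le1$ of $\sem f_m$. Substitute the chains for $m-1$ into the body of $f$, with its constants rounded to $b$ bits. Sums add widths and compositions multiply them, so the result has width $D^{O(1)}$. The body is a fixed polynomial expression, and by bounded growth its arguments have norm $2^{O(m)}$. Hence the result is within $2^{O(m)}(\delta_{m-1}+2^{-b})$ of $\sem f_m$, which has rank at most $D$. After rounding to width $D$, we still have
\[
\delta_m\le2^{O(m)}(\delta_{m-1}+2^{-b}).
\]
Thus $\delta_m\le2^{O(n^2)-b}$ for all $m\le n$. Taking $b=O(n^2+\log(1/\eps))$ reduces (b) to (a).

For a one-pass program with $r$ procedures, take $D=r+1$ by \eqref{eq:onepass}.\qed
\end{proof}

\begin{example}
The program of Example~\ref{ex:inc} has a chain whose inner factors contain the entry $\mathrm{NOT}-I$, of norm $2$. Dilating these factors one by one gives the increment with amplitude $2^{-\Omega(n)}$. Theorem~\ref{thm:compile} compiles the same text to an almost linear-size circuit, using only the fact that it denotes a unitary.
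\end{example}

\section{{FBQP} soundness and completeness}

We finally return to the characterization of~\cite{HPS23}. An \emph{extended program} is built from \pfoq{} programs and unitary one-pass programs by sequential composition and by loops that repeat their body $n$ times, where $n$ is the number of qubits. We take the constants of the one-pass components in a fixed number field closed under conjugation. By Proposition~\ref{prop:decide}, the new side condition is then decidable in polynomial time. As in~\cite{HPS23}, $\phi_Q$ denotes the encoding that pads an input with a number of qubits determined by the polynomial $Q$.

\begin{corollary}\label{cor:fbqp}
A function $F:\{0,1\}^\star\to\{0,1\}^\star$ whose output length is bounded by a polynomial is in \fbqp{} if and only if, for some polynomial $Q$, an extended program applied to $\phi_Q(\ket x)$ computes $F(x)$ with probability at least $2/3$ for every $x$.
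\end{corollary}
\begin{proof}
Completeness already holds for \pfoq~\cite{HPS23}. For soundness, unroll the loops into polynomially many components. Compile the \pfoq{} components as in~\cite{HPS23}, and the one-pass components by Theorem~\ref{thm:compile}, with total error at most $1/100$. This gives a uniform family of polynomial-size circuits that outputs $F(x)$ with probability at least $3/5$. Repetition and majority vote restore the probability $2/3$, and such families compute only functions in \fbqp~\cite{Yao93,NC}.\qed
\end{proof}

\end{document}
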